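\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{SRC}{Strengthened Rivin's Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ball}{\mathbb B}
\newcommand{\sph}{\mathbb S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Asymptotics and transcendence of conjugacy growth]{Asymptotics and transcendence of conjugacy growth in acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Antol\'in and Ciobanu conjectured that the conjugacy, primitive conjugacy and commensurability growth series of a finitely generated acylindrically hyperbolic group are transcendental. We prove this for every finite symmetric generating set. The key step is to show that these groups have purely exponential growth.

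We then obtain exact asymptotics. If $\lambda$ is the growth rate, then the sphere of radius $n$ has $c(n)\lambda^n$ elements, up to an exponentially smaller error, and each of the three counting functions is asymptotic to $c'(n)\lambda^n/n$, where $c$ and $c'$ are positive periodic sequences.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a finite symmetric generating set $X$. Let $\ball(n)$ and $\sph(n)$ be the ball and the sphere of radius $n$, and put $\lambda=\lim|\ball(n)|^{1/n}$. The \emph{conjugacy growth function} $\phi_{cj}(n)$ is the number of conjugacy classes that meet $\ball(n)$. The function $\phi_{pc}(n)$ counts only the classes of primitive elements (see Section~\ref{sec:lox}). The function $\phi_{cm}(n)$ counts commensurability classes, two elements being \emph{commensurable} if some non-zero powers of them are conjugate.

The model for these functions is Margulis' asymptotic formula for closed geodesics in negative curvature \cite{Ma}. For free groups with a free basis there is an analogous formula \cite{Ri,Co2}. For non-elementary hyperbolic groups all three functions are comparable to $\lambda^n/n$, by work of Coornaert and Knieper \cite{CK1,CK2} completed by Antol\'in and Ciobanu \cite{AC}. The latter authors deduced that the series
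\[
\cG_*(z)=\sum_{n\ge0}\phi_*(n)z^n,\qquad *\in\{cj,pc,cm\},
\]
are transcendental for such groups. This settled a conjecture of Rivin \cite{Ri}, and led them to a more general one.

\begin{SRC}[\cite{AC}]
All three series $\cG_{cj}$, $\cG_{pc}$, $\cG_{cm}$ of a finitely generated acylindrically hyperbolic group are transcendental.
\end{SRC}

Gekhtman and Yang \cite{GY} proved the transcendence of $\cG_{cj}$ when the Cayley graph itself has a strongly contracting element; see also \cite{CG}. For arbitrary generating sets the closest result is due to Ding and Yang \cite{DY2}. They show that $\phi_{cj}(n)$ is comparable to $|\ball(n)|/n$, and conclude that $\cG_{cj}$ is transcendental \emph{provided} that the growth is purely exponential, that is, $|\ball(n)|=O(\lambda^n)$. This hypothesis was left open. The bounds in \cite{DY1} are $|\ball(n)|\le\lambda^{n+o(n)}$ in general and $|\ball(n)|\le n^{O(1)}\lambda^n$ for mapping class groups. Choi \cite[Question 1.7]{Ch} asked whether the hypothesis holds for mapping class groups and $\mathrm{Out}(F_n)$, even for a single generating set.

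Our first result is the full conjecture.

\begin{theorem}\label{thm:trans}
Let $G$ be an acylindrically hyperbolic group with a finite symmetric generating set $X$. Then $\cG_{cj}$, $\cG_{pc}$ and $\cG_{cm}$ are transcendental over $\Q(z)$.
\end{theorem}

By the Chomsky--Sch\"utzenberger theorem, this contains the result of \cite{AC} that languages of shortest representatives are not unambiguous context-free. Two-sided bounds on $\phi_*$ suffice for Theorem~\ref{thm:trans}, but we can prove an asymptotic formula.

\begin{theorem}\label{thm:conj}
Let $G$ and $X$ be as above and let $*\in\{cj,pc,cm\}$. There is a periodic sequence of positive numbers $c_*(n)$ such that
\[
\phi_*(n)\sim c_*(n)\,\frac{\lambda^n}{n}\qquad(n\to\infty).
\]
\end{theorem}

To our knowledge this is new even for hyperbolic groups with arbitrary generating sets. It rests on a corresponding result for ordinary growth, which answers Choi's question.

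\begin{theorem}\label{thm:growth}
Let $G$ and $X$ be as above. There are a periodic sequence $c(n)\ge1$ and a number $\mu<\lambda$ such that
\[
|\sph(n)|=c(n)\lambda^n+O(\mu^n).
\]
In particular, $G$ has purely exponential growth.
\end{theorem}

The periodic sequences cannot be replaced by constants. In $\langle a,b\mid a^2,b^3\rangle$ with $X=\{a,b^{\pm1}\}$, the ratio $|\sph(n)|/\lambda^n$ alternates between $2$ and $3/\sqrt2$, and every conjugacy class of length greater than $1$ has even length.

The proofs have three ingredients. First, two elements can be glued by a short connector, and acylindricity bounds the multiplicity of the gluing linearly. This bounds the \emph{average} of $|\sph(n)|\lambda^{-n}$, and submultiplicativity turns that into a pointwise bound (Section~\ref{sec:glue}). The two-sided bounds on $\phi_*$ follow in Sections~\ref{sec:progress} and~\ref{sec:bounds}. Second, ShortLex words factor into pieces that are rarely long, and a finite automaton decides which concatenations of pieces are ShortLex (Section~\ref{sec:renewal}). Third, the length of a typical conjugacy class is nearly a sum of locally defined weights over its shortest elements (Section~\ref{sec:asymp}).

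\section{Transcendence: the proof of Theorem \ref{thm:trans}}

We use only the following weak form of Theorem~\ref{thm:conj}, proved in Section~\ref{sec:bounds}.

\begin{proposition}\label{prop:bounds}
There are $A,B>0$ such that $A\lambda^n/n\le\phi_*(n)\le B\lambda^n/n$ for all large $n$ and all $*\in\{cj,pc,cm\}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:trans}]
By Proposition~\ref{prop:bounds}, $\cG_*$ converges for $|z|<1/\lambda$, and it lies between two positive multiples of $\log\frac1{1-\lambda z}$ as $z\uparrow1/\lambda$. If it were algebraic, its Puiseux expansion would give $\cG_*(z)\sim c(1-\lambda z)^\alpha$ with $c\neq0$ and $\alpha\in\Q$. These two behaviours are incompatible.
\end{proof}

\section{Gluing and purely exponential growth}\label{sec:glue}

\subsection{Notation}
From now on $G$ and $X$ are as in Theorem~\ref{thm:trans}. We write $d$ and $|g|$ for distance and length with respect to $X$, and $|g|_{cj}$ for the least length of a conjugate of $g$, which we call the \emph{length} of its class. Paths and geodesics are in the Cayley graph $\Gamma(G,X)$ unless stated otherwise. The length of a word $W$ is $\ell(W)$, and $\equiv$ is equality of words. Since $G$ has non-abelian free subgroups, $\lambda>1$. The letter $C$ denotes constants that may change from line to line.

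By \cite[Theorem 1.2]{Os} there is a generating set $Z$ such that $\Gamma(G,Z)$ is hyperbolic and the action of $G$ on it is acylindrical and non-elementary. We may assume $X\subseteq Z$, so that $\|g\|:=d_Z(1,g)\le|g|$. Gromov products $(x|y)_w$ always refer to $d_Z$, and $(x|y)=(x|y)_1$. Fix $\delta\ge1$ such that
\begin{equation}\label{eq:hyp}
(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta
\end{equation}
for all points of $\Gamma(G,Z)$. We use three standard consequences of \eqref{eq:hyp}.
\begin{enumerate}
\item[(H1)] For $v,w\in G$, every $Z$-geodesic $[v,w]$ has a vertex within $d_Z$-distance $(v|w)_x+3\delta$ of $x$.
\item[(H2)] For $u\in G$, $d_Z(x,ux)\le\max\{d_Z(v,uv),d_Z(w,uw)\}+2(v|w)_x+2\delta$.
\item[(H3)] Suppose $(x_{i-1}|x_{i+1})_{x_i}\le D$ for $0<i<k$, and $d_Z(x_i,x_{i+1})>2D+4\delta$ for $0<i<k-1$. Then $(x_0|x_k)_{x_i}\le D+2\delta$ for all $i$, and $d_Z(x_0,x_k)\ge\sum_{i<k}(d_Z(x_i,x_{i+1})-2D-4\delta)$.
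\end{enumerate}
Acylindricity is used in the following form.
\begin{enumerate}
\item[(A)] For each $D$ there are $L(D)$ and $N(D)$ such that, if $d_Z(v,v')\ge L(D)$, then for any $w,w'$ at most $N(D)$ elements $u\in G$ satisfy $d_Z(uv,w)\le D$ and $d_Z(uv',w')\le D$.
\end{enumerate}

\subsection{Loxodromic and primitive elements}\label{sec:lox}
Let $E^+(g)$ be the group of elements that commute with a non-zero power of $g$. Following \cite[Definition 4.1]{AC}, an element $g$ of infinite order is \emph{primitive} if $E^+(g)=\langle g\rangle F\cong\langle g\rangle\times F$ for a finite subgroup $F$.

Put $\tau(g)=\lim\|g^k\|/k$. If $g$ is loxodromic, that is $\tau(g)>0$, then the torsion elements of $E^+(g)$ form a finite normal subgroup $F(g)$ with $E^+(g)/F(g)\cong\Z$; see \cite[Lemma 6.5, Corollary 6.6]{DGO}. We call $g$ \emph{indivisible} if it generates this quotient. An indivisible element is not a proper power. Lemma~\ref{lem:regular} will therefore show that our theorems also hold, with $c_{pc}=c_{cj}$, if ``primitive'' is taken to mean ``not a proper power''.

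Let $K$ be the maximal finite normal subgroup of $G$ \cite[Theorem 2.24]{DGO}. It is contained in every $F(g)$.

\begin{lemma}\label{lem:M}
There is $M$ such that every loxodromic $g$ satisfies $\tau(g)\ge1/M$, $|F(g)|\le M$, and
\[
d_Z(x,ux)\le M+2\sup_{k\ge1}(g^{-k}|g^k)_x\qquad(u\in F(g),\ x\in G).
\]
\end{lemma}

\begin{proof}
The first bound is \cite[Lemma 2.2]{Bo}. By \cite[III.$\Gamma$.3.3]{BH}, the $F(g)$-orbit of some vertex $v$ has $d_Z$-diameter bounded in terms of $\delta$. As $g$ normalises $F(g)$, the same holds for every $g^kv$, so (A) bounds $|F(g)|$. Since $(g^{\pm k}|g^{\pm k}v)_x\to\infty$, \eqref{eq:hyp} shows that $(g^{-k}v|g^kv)_x$ exceeds the supremum by at most $2\delta$ for large $k$. Now apply (H2).
\end{proof}

By \cite[Section 5]{AMS} there is a loxodromic element $a$ whose maximal virtually cyclic subgroup is $\langle a\rangle\times K$. Let $a_1,a_2,a_3$ be pairwise independent conjugates of $a$.

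\begin{lemma}\label{lem:special}
Given $D$, the following holds for all large $k$. An element of finite order that moves both $1$ and $a_i^k$ by $d_Z$-distance at most $D$ belongs to $K$.
\end{lemma}

\begin{proof}
The powers of $a_i$ form a quasi-geodesic. So by (H2) such an element $u$ moves each $a_i^j$, $0\le j\le k$, by at most some $D'$ independent of $k$. Fix $l>0$ with $\|a_i^l\|\ge L(D')$. The elements $a_i^{-j}ua_i^j$, $0\le j\le k-l$, move $1$ and $a_i^l$ by at most $D'$. If $k-l\ge N(D')$, two of them coincide. Then $u\in E^+(a_i)=\langle a_i\rangle\times K$, so $u\in K$.
\end{proof}

\subsection{The gluing map}
The construction below is a form of Yang's extension lemma \cite{Ya}; compare also \cite{Fu}. By independence there is $D_0$ with $(a_i^k|a_j^k)\le D_0-\delta$ for all $i\ne j$ and $k\in\Z$. Put $D_1=D_0+4\delta$. Fix $k$ so large that the three \emph{connectors} $f=a_i^k$ satisfy
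\[
\|f\|>\max\{2D_0+4\delta,\ L(D_1+3\delta)\}
\]
and that Lemma~\ref{lem:special} applies with $D=M+2D_1$. Any larger $k$ would serve equally well.

Let $g,h\in G$. By \eqref{eq:hyp}, each of the conditions
\[
(g^{-1}|f)\le D_0,\qquad(f^{-1}|h)\le D_0
\]
fails for at most one connector. Choose a connector $f=f(g,h)$ satisfying both, and set $\Phi(g,h)=gfh$.

Call $x\in G$ a \emph{mark} of $(v,w)$ if $(v|w)_x\le D_1$ and $(v|w)_{xf}\le D_1$ for some connector $f$. By (H3), $g$ is a mark of $(1,\Phi(g,h))$.

\begin{lemma}\label{lem:marks}
For all $v,w\in G$ and every interval $I$ of length $r$, at most $C(r+1)$ marks $x$ of $(v,w)$ satisfy $d_Z(v,x)\in I$.
\end{lemma}

\begin{proof}
Fix a $Z$-geodesic $[v,w]$. By (H1), $x$ and $xf$ lie within $D_1+3\delta$ of vertices $y$ and $y'$ on it. There are $O(r+1)$ possible triples $(f,y,y')$. For each of them, (A) applied to the points $1$ and $f$ leaves boundedly many choices for $x$.
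\end{proof}

\begin{proposition}\label{prop:pure}
There is $C_0$ such that for all $r,n\ge0$,
\[
\sum_{\|g\|\le r}\lambda^{-|g|}\le C_0(r+1)\qquad\text{and}\qquad\lambda^n\le|\sph(n)|\le C_0^2\lambda^n .
\]
\end{proposition}

\begin{proof}
Let $c$ be the largest $X$-length of a connector. Suppose that $T\subseteq G$ and that $\Phi$ is at most $N$-to-one on $T\times G$. For $0<z<1/\lambda$ the sum $\chi(z)=\sum_{h\in G}z^{|h|}$ is finite, and
\[
\chi(z)\sum_{g\in T}z^{|g|}\le z^{-c}\sum_{(g,h)\in T\times G}z^{|\Phi(g,h)|}\le Nz^{-c}\chi(z).
\]
Cancelling $\chi(z)$ and letting $z\uparrow1/\lambda$ gives
\begin{equation}\label{eq:cancel}
\sum_{g\in T}\lambda^{-|g|}\le N\lambda^c .
\end{equation}
A pair $(g,h)$ is determined by $g$, its connector and $\Phi(g,h)$. So for $T=\{g:\|g\|\le r\}$, Lemma~\ref{lem:marks} allows $N=C(r+1)$. This proves the first assertion.

The sequence $s_n=|\sph(n)|\lambda^{-n}$ is submultiplicative and $s_n^{1/n}\to1$, so $s_n\ge1$. Moreover $\sqrt{s_n}\le\sqrt{s_js_{n-j}}\le(s_j+s_{n-j})/2$. Averaging over $j$, and using $\|g\|\le|g|$, we obtain
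\[
\sqrt{s_n}\le\frac1{n+1}\sum_{j=0}^ns_j\le C_0.\qedhere
\]
\end{proof}

The last step is in the spirit of Hutchcroft's Tauberian lemma for self-avoiding walks \cite[Lemma 3.4]{Hu}. We will use the bound $|\ball(n)|\le C\lambda^n$ without further comment. The next lemma is needed only in Section~\ref{sec:asymp}.

\begin{lemma}\label{lem:torsion}
Let $T_D$ be the set of $g\in G$ for which some $u\notin K$ of finite order satisfies $\|u\|\le D$ and $\|g^{-1}ug\|\le D$. Then $|T_D\cap\sph(n)|=o(\lambda^n)$.
\end{lemma}

\begin{proof}
For this proof, increase $k$ so that Lemma~\ref{lem:special} applies with the constant $D'=D+2D_1+4\delta$. By \eqref{eq:cancel}, it suffices to show that the fibres of $\Phi$ on $T_D\times G$ have bounded size.

Suppose $w=\Phi(g,h)=\Phi(g',h')$ with $g'\in T_D$, and let $f=f(g,h)$. Assume that $\|g'\|>\|g\|+\|f\|+3D_1+\delta$. For $x\in\{g,gf\}$ we have $(1|w)_x\le D_1$ and
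\[
(g'|w)_x\ge d_Z(x,w)-d_Z(g',w)\ge\|g'\|-\|x\|-2D_1>D_1+\delta .
\]
Hence $(1|g')_x\le D_1+\delta$. By (H2), the element $u$ associated with $g'$ moves $g$ and $gf$ by at most $D'$. Thus $g^{-1}ug\in K$, a contradiction. So the values of $\|g\|$ in a fibre lie in an interval of bounded length, and Lemma~\ref{lem:marks} applies.
\end{proof}

\section{Divergence and linear progress}\label{sec:progress}

We begin with a version of Sisto's geometric separation \cite{Si} and of the superlinear divergence of Mathieu and Sisto \cite{MS}; see also \cite[Section 6]{AC}. Given a function $\pi$ on $G$, a path \emph{crosses} $[s,t]$ if it has a vertex with $\pi\le s$ and a vertex with $\pi\ge t$.

\begin{lemma}\label{lem:div}
For every $\eta>0$ there is $\Delta(\eta)$ with the following property. Let $v,w\in G$, let $\pi(x)=(x|w)_v$, and let $I$ be an interval of length $l\ge\Delta(\eta)$. If two paths $p,q$ of length at most $l/\eta$ cross $I$, then there are vertices $x\in p$ and $y\in q$ with $\pi(x),\pi(y)\in I$ and $d(x,y)\le\Delta(\eta)$.
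\end{lemma}

\begin{proof}
Let $\gamma$ be a $Z$-geodesic from $v$ to $w$, parametrised by length. Suppose $\pi(x)+2\delta<t<\pi(x')-2\delta$. Then
\[
(v|x)_{\gamma(t)}\ge t-\pi(x)>2\delta,\qquad(x'|w)_{\gamma(t)}\ge\pi(x')-t>2\delta .
\]
As $(v|w)_{\gamma(t)}=0$, we get $(x|x')_{\gamma(t)}\le2\delta$. By (H1), every $Z$-geodesic $[x,x']$ has a vertex within $5\delta$ of $\gamma(t)$.

Write $I=[s,s+l]$ and $L=L(10\delta)+20\delta$. Assume $l\ge L$ and put $k=\lfloor l/L\rfloor$. Follow $p$ from a vertex with $\pi\le s$ to one with $\pi\ge s+l$. For $0\le j\le k$ let $x_j$ be the first vertex with $\pi\ge s+jL$; then $\pi(x_j)\le s+jL+1$. Define $y_j\in q$ in the same way. For some $j<k$, both $d(x_j,x_{j+1})$ and $d(y_j,y_{j+1})$ are at most $4L/\eta$.

Join $1$ to each element of $\ball(4L/\eta)$ by a $Z$-geodesic, and let $\Omega$ be the finite set of vertices used. By the first paragraph, the points $\gamma(s+jL+4\delta)$ and $\gamma(s+(j+1)L-4\delta)$ lie within $5\delta$ of $x_j\omega_1$ and $x_j\omega_2$ respectively, and of $y_j\omega_1'$ and $y_j\omega_2'$ respectively, for some $\omega_i,\omega_i'\in\Omega$. Thus $d_Z(\omega_1,\omega_2)\ge L(10\delta)$ and $d_Z(y_j^{-1}x_j\omega_i,\omega_i')\le10\delta$. By (A), $y_j^{-1}x_j$ lies in a finite set depending only on $\eta$.
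\end{proof}

\begin{lemma}\label{lem:shadow}
For every $\eta>0$ there is $C_\eta$ such that, for all $w\in G$ and all $n$, at most $C_\eta\lambda^{(1-\eta/2)n}$ elements $g\in\sph(n)$ satisfy $(g|w)\ge\eta n$.
\end{lemma}

\begin{proof}
We may assume that $n$ is large. Fix a geodesic $q$ from $1$ to one such element, and let $p$ be a geodesic from $1$ to another, $g$. Both cross $[\eta n/2,\eta n]$ for $\pi=(\,\cdot\,|w)$. So $p$ passes within $\Delta=\Delta(\eta/2)$ of some $q(j)$ with $j\ge\eta n/2$. Then $d(q(j),g)\le n-j+2\Delta$. Now sum $|\ball(n-j+2\Delta)|$ over $j$.
\end{proof}

The case $n_2=0$ of the next proposition is the growth gap theorem of Ding and Yang \cite{DY2}. Proposition~\ref{prop:pure} permits a short proof by a different method.

\begin{proposition}\label{prop:gap}
There are $\e,\theta\in(0,1)$ such that, whenever $n=n_1+n_2$, at most $C(\theta\lambda)^n$ pairs $(g_1,g_2)\in\sph(n_1)\times\sph(n_2)$ satisfy $\|g_1g_2\|\le3\e n$.
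\end{proposition}

\begin{proof}
For $\beta>0$ put
\[
J_\beta(n)=\sup_{x\in G}\ \lambda^{-n}\sum_{g\in\sph(n)}e^{-\beta(\|xg\|-\|x\|)} .
\]
This sequence is finite and submultiplicative, and the number of pairs in question is at most $e^{3\beta\e n}J_\beta(n_1)J_\beta(n_2)\lambda^n$. It suffices to find $\beta$ and $m$ with $J_\beta(m)<1$, for then $J_\beta$ decays exponentially and any small $\e$ will do.

Choose $\alpha>0$ with $3eC_0\alpha\le1/4$, and then $t>0$ with $C_0^2e^{1-t\alpha}\le1/4$. For large $N$, Proposition~\ref{prop:pure} bounds by $3C_0\alpha N$ the sum of $\lambda^{-|g|}$ over all $g$ with $N<|g|\le2N$ and $\|g\|\le\alpha|g|$. Hence there are arbitrarily large $m$ for which at most $3C_0\alpha\lambda^m$ elements of $\sph(m)$ have $\|g\|\le\alpha m$. Take such an $m$, and put $\beta=t/m$.

We have $\|xg\|-\|x\|=\|g\|-2(x^{-1}|g)$. The elements with $(x^{-1}|g)<m/(2t)$ therefore contribute at most $e(3C_0\alpha+C_0^2e^{-t\alpha})\le1/2$ to $J_\beta(m)$. Each remaining term is at most $e^t$. By Lemma~\ref{lem:shadow}, their total contribution tends to $0$ as $m\to\infty$, uniformly in $x$.
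\end{proof}

We fix $\e$ and $\theta$ for the rest of the paper. A set of elements, words or conjugacy classes is \emph{negligible} if it has $O(\mu^n)$ members of length $n$ for some $\mu<\lambda$.

Order $X$, and let $W_g$ be the lexicographically least geodesic word for $g$. The ShortLex language $\cL=\{W_g:g\in G\}$ is closed under taking subwords. A \emph{$g$-path of period $n$} is a bi-infinite path $p$ with $p(t+n)=gp(t)$ for all $t\in\Z$. For $g\in\sph(n)$, let $p_g$ be the $g$-path of period $n$ that reads $W_g$ from $p_g(0)=1$. An integer $t$ is \emph{$m$-fast for $g$} if
\[
d_Z(p_g(t),p_g(j))\ge\e|j-t|\qquad\text{whenever }m\le|j-t|\le n.
\]

\begin{corollary}\label{cor:fast}
\begin{enumerate}
\item[(a)] For all $m,n,t$, the integer $t$ is $m$-fast for all but at most $C\theta^m\lambda^n$ elements of $\sph(n)$.
\item[(b)] The set $\{g:\tau(g)<\e|g|\}$ is negligible.
\end{enumerate}
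\end{corollary}

\begin{proof}
(a) Fix $j$ and let $l=|j-t|\le n$. There is a factorisation $W_g\equiv W_1W_2W_3$, with lengths independent of $g$, such that the label of $p_g$ between $t$ and $j$ is $W_2$ or $W_3W_1$. By Propositions~\ref{prop:pure} and~\ref{prop:gap}, the inequality fails for at most $C\theta^l\lambda^n$ elements. Sum over $j$.

(b) Split $W_g$ into halves, so that $g=g_1g_2\in\sph(n)$. By Proposition~\ref{prop:gap} and Lemma~\ref{lem:shadow}, outside a negligible set we have $\|g_i\|>3\e|g_i|$ and $(g_1^{-1}|g_2),(g_2^{-1}|g_1)\le\e n/4$. For large $n$, (H3) applied to $1,g_1,g,gg_1,g^2,\dots$ gives $\tau(g)\ge2\e n-8\delta\ge\e n$.
\end{proof}

\section{Proof of Proposition \ref{prop:bounds}: the two-sided bounds}\label{sec:bounds}

For $\phi_{cj}$ the bounds also follow by combining Proposition~\ref{prop:pure} with \cite{DY2}. We give a direct proof that covers all three functions. As in \cite{CK2,AC}, the upper bound comes from counting cyclic permutations.

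\subsection{Regular classes and the upper bound}

\begin{lemma}\label{lem:axes}
There is $R_0$ such that any two $g$-paths $p,q$ with periods at most $\tau(g)/\e$ contain vertices at distance at most $R_0$.
\end{lemma}

\begin{proof}
Let $s=d(p(0),q(0))$ and $\pi(x)=(x|g^kp(0))_{p(0)}$. The first $k$ periods of either path cross $[s,k\tau(g)-s]$. For large $k$, Lemma~\ref{lem:div} applies with $\eta=\e/2$.
\end{proof}

\begin{definition}
A conjugacy class $[g]$ of length $n\ge1$ is \emph{regular} if $\tau(g)\ge\e n$ and $g$ is not commensurable with any element of $\ball(2n/3)$.
\end{definition}

\begin{lemma}\label{lem:regular}
\begin{enumerate}
\item[(a)] A commensurability class contains at most $2M$ conjugacy classes of indivisible elements.
\item[(b)] The non-regular classes form a negligible set.
\item[(c)] For large $n$, a regular class of length $n$ consists of indivisible elements, and at least $n/(2M)$ of them lie in $\sph(n)$.
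\end{enumerate}
\end{lemma}

\begin{proof}
An element commensurable with a loxodromic $h$ is conjugate into $E^+(h)$. By Lemma~\ref{lem:M}, this group has at most $2M$ indivisible elements, which gives (a). It also has at most $2M^2n$ elements with $0<\tau\le n$. So at most $2M^2n|\ball(2n/3)|$ loxodromic classes of length $n$ are commensurable with an element of $\ball(2n/3)$. With Corollary~\ref{cor:fast}(b), this gives (b).

For (c), let $g\in\sph(n)$ lie in the class and put $p=p_g$. Every element of $E^+(g)$ of infinite order is commensurable with $g$. Hence
\begin{equation}\label{eq:short}
u\in E^+(g)\ \text{ and }\ |u|_{cj}\le2n/3\quad\Longrightarrow\quad u\in F(g).
\end{equation}
Any $u\in E^+(g)$ commutes with some $g^s$, $s>0$, so that $p$ and $up$ are $g^s$-paths of period $sn$. By Lemma~\ref{lem:axes}, $d(up(i),p(j))\le R_0$ for some $i,j$. Choose $k$ with $|j+kn-i|\le n/2$. Then $d(g^kup(i),p(i))\le n/2+R_0$, so $g^ku\in F(g)$ when $n\ge6R_0$. Thus $g$ is indivisible.

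The conjugates $g_t=p(t)^{-1}gp(t)$ lie in $\sph(n)$. Suppose $g_t=g_s$ with $|t-s|\le n/2$. Then $p(s)^{-1}p(t)$ commutes with $g_s$ and has length exactly $|t-s|$. By \eqref{eq:short} for $g_s$, it lies in $F(g_s)$. So each $s$ admits at most $2M$ such $t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bounds} (upper bound)]
By Lemma~\ref{lem:regular} there are $O(\lambda^n/n)$ conjugacy classes of length exactly $n$. Summing gives $\phi_{cj}(n)=O(\lambda^n/n)$. Finally, $\phi_{pc}$ and $\phi_{cm}$ are at most $\phi_{cj}$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Proposition \ref{prop:bounds} (lower bound)]
The centraliser $G_0$ of $K$ has finite index in $G$ and contains the connectors. The elements with $\|g\|\le2D_0+4\delta$ form a negligible set. For each other $g\in G_0$, put $w=fg$ with $f=f(g,g)$. For some $A_0>0$ and all large $n$, this produces a set $\mathcal W$ of at least $A_0\lambda^n$ elements of $G_0\cap\ball(n)$.

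Apply (H3) to the sequence $\dots,g^{-1},1,f,w,wf,\dots$. It shows that $w$ is loxodromic and that
\begin{equation}\label{eq:axis}
(w^{-N}|w^N)_1\le D_0+2\delta,\qquad(w^{-N}|w^N)_f\le D_0+2\delta\qquad(N\ge1).
\end{equation}
Lemmas~\ref{lem:M} and~\ref{lem:special} now give $F(w)=K$.

Suppose that $w_1,\dots,w_k\in\mathcal W$ are distinct conjugates of $w\in\mathcal W$, say $w_i=x_i^{-1}wx_i$. For $J\ge1$, the $kJ$ elements $x=w^jx_i$ with $0\le j<J$ are distinct. Translating \eqref{eq:axis} for $w_i$ by $x$ bounds the Gromov product of $w^{-N}x$ and $w^Nx$ at $x$ and at $xf_i$, where $f_i$ is the connector of $w_i$. By \eqref{eq:hyp}, all these $x$ are therefore marks of $(w^{-N},w^N)$ once $N$ is large. They form a set of $d_Z$-diameter at most $Jn+2\max_i\|x_i\|$. Applying Lemma~\ref{lem:marks} and letting $J\to\infty$ gives $k\le Cn$.

So $\mathcal W$ meets at least $A_0\lambda^n/(Cn)$ conjugacy classes. By Lemma~\ref{lem:regular}, all but $o(\lambda^n/n)$ of them consist of indivisible elements. For these, $E^+(w)=\langle w\rangle\times K$, so $w$ is primitive. This bounds $\phi_{pc}$ and $\phi_{cj}$ from below, and Lemma~\ref{lem:regular}(a) does the same for $\phi_{cm}$.
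\end{proof}

The proof of Theorem~\ref{thm:trans} is now complete.

\section{Proof of Theorem \ref{thm:growth}: renewal in the ShortLex language}\label{sec:renewal}

The \emph{$r$-type} of $g$, or of $W_g$, consists of the following data:
\begin{itemize}
\item the first $r$ and the last $r$ letters of $W_g$ (the whole word if it is shorter);
\item the function $(x,y)\mapsto|xgy|-|g|$ on $\ball(r)\times\ball(r)$;
\item the automorphism of $K$ induced by $g$.
\end{itemize}
There are finitely many $r$-types. Since $|\sph(n)|\ge\lambda^n$, Theorem~\ref{thm:growth} follows from the case $r=0$ of the next result.

\begin{theorem}\label{thm:types}
There is an integer $P\ge1$ with the following property. For every $r$ and every $r$-type $T$, the number of elements of type $T$ in $\sph(n)$ is $c_T(n)\lambda^n+O(\mu^n)$, where $c_T$ is $P$-periodic and $\mu<\lambda$.
\end{theorem}

The proof combines the idea of Cannon's cone types \cite{Ca} with a factorisation modelled on Kesten's irreducible bridges \cite{Ke} and on Ornstein--Zernike theory \cite{CIV}.

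\subsection{Bottlenecks}
A finite path $p$ is \emph{$m$-straight at $t$} if its restriction to $\{j:|j-t|\le m\}$ is geodesic and $d_Z(p(t),p(j))\ge\e|j-t|$ whenever $|j-t|\ge m$. We show that geodesics cannot avoid such a point. Similar arguments are used for random walks in \cite{MS}.

\begin{lemma}\label{lem:neck}
For every sufficiently large $m$ there is $R(m)\ge m$ such that the following holds. Let $p$ be defined on $[-i_0,j_0]$ and $m$-straight at $0$, with $p(0)=1$.
\begin{enumerate}
\item[(a)] $(p(-i)|p(j))\le\e m/2$ for all $0\le i\le i_0$ and $0\le j\le j_0$.
\item[(b)] Let $r\ge0$. If a geodesic $q$ starts within $\max\{r,\e i_0/2\}$ of $p(-i_0)$ and ends within $\max\{r,\e j_0/2\}$ of $p(j_0)$, then it passes within $\kappa(r):=R(m)+3r/\e$ of $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=\lceil\delta/\e\rceil$. We first claim that
\begin{equation}\label{eq:conv}
(p(j)|p(j'))\ge\e j-k-\delta\qquad(m\le j\le j').
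\end{equation}
If $j'-j\le k$, the product is at least $\|p(j)\|-k\ge\e j-k$. The general case follows by downward induction on $j$, applying \eqref{eq:hyp} to $p(j),p(j+k),p(j')$. The same estimate holds on the negative side.

(a) Suppose that $i,j\le m$ and $(p(-i)|p(j))\ge\e m/4$. The restrictions of $p$ to $[-i,0]$ and $[0,j]$ both cross $[\e m/8,\e m/4]$ for $\pi=(\,\cdot\,|p(j))$. Lemma~\ref{lem:div} gives $i',j'\in[\e m/8,m]$ with
\[
i'+j'=d(p(-i'),p(j'))\le\Delta(\e/8),
\]
which is impossible for large $m$. For general $i,j$, compare with $\min\{i,m\}$ and $\min\{j,m\}$ using \eqref{eq:conv} and \eqref{eq:hyp}. This gives the bound $\e m/4+2\delta\le\e m/2$.

(b) If $r$ exceeds $\e i_0/2$ or $\e j_0/2$, then an endpoint of $q$ lies within $3r/\e$ of $1$. So we may assume $r=0$. Call an index $t$ \emph{close} if $d(p(t),q)\le\e|t|/2$. Take the least $i,j\ge0$ such that $-i$ and $j$ are close. By symmetry assume $i\le j$. It suffices to bound $j$ in terms of $m$, so suppose that $j$ is large.

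Let $y_-,y_+\in q$ be nearest to $p(-i)$ and $p(j)$. The subpath of $q$ between them has length at most $3j$. Put $\pi=(\,\cdot\,|p(j))$, so that $\pi(y_+)\ge\e j/2$. We also have $\pi(y_-)\le3m$. Indeed, if $i\le2m$ then $|y_-|\le3m$. Otherwise $(y_-|p(-i))\ge\e i/2>\e m/2+\delta$, and (a) gives $\pi(y_-)\le\e m/2+\delta$.

Hence both this subpath and $p|_{[0,j]}$ cross $[\e j/4,\e j/2]$. Lemma~\ref{lem:div} gives $t\in[0,j]$ with
\[
d(p(t),q)\le\Delta(\e/12),\qquad\e j/4\le(p(t)|p(j))\le\e j/2 .
\]
Then $t\ge\e j/4$, so $t\ge m$ and $t$ is close. By \eqref{eq:conv}, $t<j$. This contradicts the choice of $j$.
\end{proof}

\subsection{Cuts and bridges}
Let $m$ be large. Define $\psi(t)=0$ for $t<m$, $\psi(t)=\e(t+2m)$ if $t$ is a positive multiple of $m$, and $\psi(t)=\e t$ otherwise. Then $\psi(t)\le3\e t$, and
\begin{equation}\label{eq:psi}
\psi(s+t)\le\psi(s)+\psi(t)-\e m\qquad\text{if }s,t>0\text{ and }m\mid s.
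\end{equation}

\begin{definition}
A word, possibly empty, is \emph{forward} if each of its prefixes $W'$ satisfies $\|W'\|\ge\psi(\ell(W'))$. It is \emph{backward} if the same holds for its suffixes and its length is divisible by $m$. A \emph{bridge} is a non-empty word of $\cL$ that is both forward and backward. A \emph{cut} of $W\in\cL$ is a factorisation $W\equiv UV$ into non-empty words with $U$ backward and $V$ forward.
\end{definition}

Say that $U$ and $V$ \emph{fit} if the last $m$ letters of $U$ followed by the first $m$ letters of $V$ form a geodesic word. If $U$ is backward, $V$ is forward and they fit, then $UV$ labels a path that is $m$-straight at the junction. Lemma~\ref{lem:neck}(a) gives $\|U'V'\|\ge\|U'\|+\|V'\|-\e m$ for every suffix $U'$ of $U$ and prefix $V'$ of $V$. With \eqref{eq:psi}, this proves the first of the following two facts.
\begin{enumerate}
\item[(C1)] Let $Q$ be a bridge. If $V$ is forward and $Q,V$ fit, then $QV$ is forward. If $U$ is backward and $U,Q$ fit, then $UQ$ is backward.
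\item[(C2)] If $W\equiv UV$ is a cut, then the other cuts of $W$ occur exactly at the cuts of $U$ and of $V$.
\end{enumerate}
For (C2), a cut of $W$ inside $U$ or $V$ clearly restricts to a cut of that word. Conversely, if $V\equiv V_1V_2$ is a cut, then $V_1$ is a bridge, so $UV_1$ is backward by (C1). Cuts of $U$ are treated in the same way.

\begin{lemma}\label{lem:cutfree}
If $m$ is large enough, the words of $\cL$ without cuts form a negligible set.
\end{lemma}

\begin{proof}
Let $W\in\cL$ have length $n>m$ and no cut. Call an interval $[i,j]\subseteq[0,n]$ with integer endpoints \emph{slow} if $j-i\ge m$ and the corresponding subword $W'$ has $\|W'\|\le3\e(j-i)$. Every multiple of $m$ in $(0,n)$ is an endpoint of a slow interval.

Select disjoint slow intervals greedily, longest first. Every point of $[0,n]$ is within $m$ of a slow interval, and every slow interval meets a selected one that is at least as long. So the selected intervals, dilated by a factor $5$, cover $[0,n]$. They therefore have total length at least $n/5$, and there are $k\le n/m$ of them. By Propositions~\ref{prop:pure} and~\ref{prop:gap}, the number of possible words $W$ is at most
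\[
\theta^{n/5}\lambda^n\sum_{k\le n/m}\binom{n+1}{2k}C^{2k+1},
\]
with $C$ independent of $m$. The exponential growth rate of the sum tends to $1$ as $m\to\infty$.
\end{proof}

\subsection{The renewal equation}

\begin{proof}[Proof of Theorem \ref{thm:types}]
Fix $m$ as in Lemmas~\ref{lem:neck} and~\ref{lem:cutfree}. Let $U$ be backward, $Q$ a bridge and $V$ forward, and suppose that $U,Q$ fit and $Q,V$ fit. Let $x,y\in\ball(r)$, and consider any geodesic from $x^{-1}$ to $UQVy$. Apply Lemma~\ref{lem:neck}(b) to it at the junction of $U$ and $QV$. Then apply the lemma to the remainder of the geodesic at the junction of $Q$ and $V$. We find that the geodesic passes through $Uu$ and then through $UQv$, for some $u,v\in\ball(\rho)$, where $\rho=\kappa(\kappa(r))$. Hence
\begin{equation}\label{eq:minplus}
|xUQVy|=\min_{u,v\in\ball(\rho)}\big(|xUu|+|u^{-1}Qv|+|v^{-1}Vy|\big).
\end{equation}
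If $\ell(U),\ell(V)\ge2r/\e$, we may instead take $\rho=R_1:=\lceil\kappa(\kappa(0))\rceil$, which does not depend on $r$.

\smallskip
\emph{Step 1: finitely many states.} Call bridges $Q,Q'$ \emph{equivalent} if, for all backward $U$ and forward $V$, we have $UQV\in\cL$ exactly when $UQ'V\in\cL$, and in that case the two words have the same $R_1$-type. We show that there are finitely many equivalence classes.

Put $R_2=\lceil\kappa(\kappa(R_1))\rceil\ge2R_1$. Let $\Lambda(Q)$ be the set of $v\in\ball(2R_1)$ such that $Qv$ is represented by a word of length $\ell(Q)$ that lexicographically precedes $Q$. It suffices to show that $Q,Q'$ are equivalent if they have the same $R_2$-type and $\Lambda(Q)=\Lambda(Q')$.

Suppose $UQV\in\cL$. Then $Q'$ also fits with $U$ and $V$, and \eqref{eq:minplus} gives
\[
|xUQ'Vy|-\ell(Q')=|xUQVy|-\ell(Q)\qquad(x,y\in\ball(R_1)).
\]
So $UQ'V$ is geodesic, and it has the required type provided that it lies in $\cL$. If it does not, it is preceded by a geodesic word $U_1Q_1V_1$ for the same element, with $\ell(U_1)=\ell(U)$ and $\ell(Q_1)=\ell(Q')$. This geodesic passes within $R_1$ of both junctions. So $U_1=Uu$ and $U_1Q_1=UQ'v$ in $G$, with $u,v\in\ball(2R_1)$. We now replace $Q_1$ by a word of length $\ell(Q)$.
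\begin{itemize}
\item If $U_1\not\equiv U$, use a geodesic word for $u^{-1}Qv$. It has length $\ell(Q)$ because $|u^{-1}Q'v|=\ell(Q')$.
\item If $U_1\equiv U$ and $Q_1\not\equiv Q'$, then $v\in\Lambda(Q')=\Lambda(Q)$. Use a word for $Qv$ that precedes $Q$.
\item If $U_1Q_1\equiv UQ'$, use $Q$.
\end{itemize}
In each case we obtain a geodesic word that represents $UQV$ and precedes it. This contradicts $UQV\in\cL$.

\smallskip
\emph{Step 2: the series of bridges.} Let $\mathcal Q_1,\dots,\mathcal Q_k$ be the equivalence classes, and put $f_i(z)=\sum_{Q\in\mathcal Q_i}z^{\ell(Q)}$. Let $Q_0$ be a bridge. By (C1), whether $QQ_0$ lies in $\cL$, and if so the class of this bridge, depend only on $Q_0$ and the class of $Q$.

Let $b_i(z)$ be the length generating function of the cut-free bridges in $\mathcal Q_i$. Let $A_{ij}(z)$ be that of the cut-free bridges $Q_0$ with $\mathcal Q_iQ_0\subseteq\mathcal Q_j$. Splitting a bridge at its last cut and using (C2), we obtain an equation of row vectors
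\[
f=b+fA .
\]
By Lemma~\ref{lem:cutfree}, $b$ and $A$ are holomorphic on a disc of radius greater than $1/\lambda$. As $A(0)=0$, the vector $f=b(I-A)^{-1}$ is meromorphic on that disc.

Suppose that $|\zeta|=1$ and $\det(I-A(\zeta/\lambda))=0$. We claim that $\zeta$ is a root of unity. For $0<z<1/\lambda$ the vector $f(z)$ is positive and $f(z)A(z)\le f(z)$. So $A(z)$, and by continuity $A(1/\lambda)$, has spectral radius at most $1$. Put $A$ in block triangular form. Some irreducible diagonal block $A'$ has a vector $\xi\ne0$ with $A'(\zeta/\lambda)\xi=\xi$. Then $|\xi|\le A'(1/\lambda)|\xi|$ entrywise. Pairing with the positive left Perron vector of $A'(1/\lambda)$ forces equality, and hence all entries of $\xi$ are non-zero. Equality in the triangle inequality now gives $\zeta^n\xi_j/|\xi_j|=\xi_i/|\xi_i|$ whenever $z^n$ occurs in $A'_{ij}$. Multiplying these relations around a cycle proves the claim.

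There are only finitely many such $\zeta$. Choose $P$ with $\zeta^P=1$ for all of them.

\smallskip
\emph{Step 3: arbitrary words.} Fix $r$ and an integer $s>2r/\e$. Let $\mathcal U$ consist of the backward words in $\cL$ of length at least $s$ that have no cut at distance $\ge s$ from the beginning. Let $\mathcal V$ consist of the forward words in $\cL$ of length at least $s$ that have no cut at distance $\ge s$ from the end. Both sets are negligible, by (C2) and Lemma~\ref{lem:cutfree}. For the same reason, so is the set of words in $\cL$ with at most one cut at distance $\ge s$ from both ends.

The remaining words of $\cL$ are exactly those of the form $UQV$ with $U\in\mathcal U$, $V\in\mathcal V$ and $Q$ a bridge. This expression is unique, since the junctions must be the first and last cuts at distance $\ge s$ from both ends. Whether $UQV\in\cL$ depends only on $U$, $V$ and the class of $Q$. By \eqref{eq:minplus} with $\rho=R_1$, the same is true of its $r$-type.

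So the generating function of the elements of type $T$ is $H_0+\sum_iH_if_i$, where the $H_i$ are holomorphic on a disc of radius greater than $1/\lambda$. By Proposition~\ref{prop:pure}, this function is $O(1/(1-\lambda|z|))$ for $|z|<1/\lambda$. Its poles in the closed disc $|z|\le1/\lambda$ are therefore simple, and by Step 2 they lie at points $\zeta/\lambda$ with $\zeta^P=1$. Subtracting their principal parts proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:conj}: the asymptotic formula}\label{sec:asymp}

In this section $P$ is fixed, and $m$ is again an arbitrary large integer.

\subsection{Shortest representatives}
Call $g$ \emph{minimal} if $|g|=|g|_{cj}$, and \emph{$r$-minimal} if $|x^{-1}gx|\ge|g|$ for all $x\in\ball(r)$. A $g$-path of period $|g|_{cj}$ is geodesic on every interval of that length, and $x^{-1}gx$ is minimal for each of its vertices $x$.

\begin{lemma}\label{lem:sync}
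For large $m$ there is an integer $R\ge m$ such that the following holds whenever $n\ge2m$, $g\in\sph(n)$ and $\tau(g)\ge\e n$.
\begin{enumerate}
\item[(a)] If $g$ is $R$-minimal and $0$ is $m$-fast for $g$, then $g$ is minimal.
\item[(b)] If $g$ is minimal and $q$ is a $g$-path of period $n$, there is $a\in\Z$ with $d(p_g(t),q(a+t))\le R$ for every $t$ that is $m$-fast for $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $R\ge2\kappa(R_0)+R_0$. Let $p=p_g$, and let $q$ be a $g$-path of period $n'=|g|_{cj}$. By Lemma~\ref{lem:axes} there are $i,j$ with $d(p(i+kn),q(j+kn'))\le R_0$ for all $k$. Suppose that $t$ is $m$-fast and that $p|_{[t-m,t+m]}$ is geodesic. Choose $k$ with $t\in[i+kn,i+(k+1)n]$. This period of $p$ is $m$-straight at $t$. By Lemma~\ref{lem:neck}(b), the corresponding period of $q$ passes within $\kappa(R_0)$ of $p(t)$.

In case (a), $m$-minimality makes $p|_{[-m,n-m]}$ geodesic, so we may take $t=0$. Then $q$ has a vertex $x\in\ball(R)$, and $n'=|x^{-1}gx|\ge n$. In case (b), both periods are geodesics and their initial points are within $R_0$ of each other, so $a=j-i$ works.
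\end{proof}

Call a conjugacy class $[g]$ \emph{typical} if it is regular, $g$ is indivisible and $F(g)=K$. In that case $E^+(g)=K\rtimes\langle g\rangle$ and $C_G(g)=\langle g\rangle\times C_K(g)$.

\begin{lemma}\label{lem:typical}
Only $o(\lambda^n/n)$ classes of length $n$ are not typical, and together they contain $o(\lambda^n)$ elements of $\sph(n)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:regular}, the first assertion follows from the second. By Corollary~\ref{cor:fast}, and since $m$ may be taken arbitrarily large, it suffices to count the minimal $g\in\sph(n)$ with $\tau(g)\ge\e n$ for which $0$ is $m$-fast, with $m$ fixed.

Suppose that $g$ and $x^{-1}gx$ are two such elements. Lemma~\ref{lem:sync}(b), applied to $x^{-1}gx$ and $x^{-1}p_g$, shows that $x$ is within $R$ of $p_g$. So a class contains at most $n|\ball(R)|$ of them. By Lemma~\ref{lem:regular}, those that are divisible or lie in non-regular classes form a negligible set.

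For the others, $p_g|_{[-n,n]}$ is $m$-straight at $0$, so $(g^{-1}|g)\le\e m/2$. For large $n$, (H3) gives $(g^{-k}|g^k)\le\e m/2+2\delta$ for all $k\geq1$. By Lemma~\ref{lem:M}, every $u\in F(g)$ has $\|u\|\le D:=M+\e m+4\delta$. As $g$ normalises $F(g)$, either $F(g)=K$ or $g\in T_D$. Lemma~\ref{lem:torsion} completes the proof.
\end{proof}

\subsection{Counting classes with local weights}
Different classes of length $n$ have different numbers of minimal elements. We compensate for this with a weight that depends only on the type of an element.

\begin{proposition}\label{prop:limit}
Let $\Theta\subseteq\mathrm{Aut}(K)$ be invariant under conjugation. Let $\sigma_\Theta(n)$ be the number of typical classes of length $n$ whose elements act on $K$ by automorphisms in $\Theta$. Then $n\lambda^{-n}\sigma_\Theta(n)$ converges along each residue class modulo $P$.
\end{proposition}

\begin{proof}
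Let $\cM_n$ be the set of minimal elements in these classes. Fix a large $m$, take $R$ from Lemma~\ref{lem:sync}, fix an integer $r>2R$, and let $n\ge24r$. Below, $C$ does not depend on $m$ or $r$. For $g\in\sph(n)$ define
\begin{align*}
\nu_\rho(g,y)&=\#\{x\in G:\ d(x,y)\le\rho,\ |x^{-1}gx|\le|g|\},\\
\omega_r(g)&=|C_K(g)|\sum_{|t|\le r}\frac1{\nu_r(g,p_g(t))}.
\end{align*}
Each denominator counts at least $r+1$ vertices of $p_g$, so $\omega_r\le2|K|$. Let $\Sigma_r(n)$ be the sum of $\omega_r(g)$ over the $r$-minimal $g\in\sph(n)$ that act on $K$ by an element of $\Theta$. Both the weight and these conditions depend only on the $2r$-type of $g$. By Theorem~\ref{thm:types}, $\lambda^{-n}\Sigma_r(n)$ converges along each residue class modulo $P$. By Corollary~\ref{cor:fast} and Lemmas~\ref{lem:sync}(a) and~\ref{lem:typical},
\begin{equation}\label{eq:local}
\Big|\Sigma_r(n)-\sum_{g\in\cM_n}\omega_r(g)\Big|\le C\theta^m\lambda^n+o(\lambda^n).
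\end{equation}
We will prove that
\begin{equation}\label{eq:weights}
\Big|n\sigma_\Theta(n)-\sum_{g\in\cM_n}\omega_r(g)\Big|\le C\Big(\theta^m+\frac Rr\Big)\lambda^n .
\end{equation}
Choosing first $m$ and then $r$ large, \eqref{eq:local} and \eqref{eq:weights} show that $n\lambda^{-n}\sigma_\Theta(n)$ is a Cauchy sequence along each residue class, as required.

Fix $g\in\cM_n$, and write $q=p_g$ and $\nu_\rho(y)=\nu_\rho(g,y)$. We first note that
\begin{equation}\label{eq:embed}
d(q(i),q(j))\le n/6\quad\Longrightarrow\quad d(q(i),q(j))=|i-j|.
\end{equation}
This is clear if $|i-j|\le n$. Otherwise $j=i'+sn$ with $s\ne0$ and $|i'-i|\le n/2$. Then $|g^s|_{cj}\le2n/3$, contrary to regularity.

Write $g^x=x^{-1}gx$. Let $Y$ be a set of representatives for the orbits of $\langle g\rangle$ acting by left multiplication on $\{x:|g^x|=n\}$. The map $x\mapsto g^x$ from $Y$ onto $[g]\cap\sph(n)$ is $|C_K(g)|$-to-one. With $p^x=xp_{g^x}$, which is a $g$-path through $x$, we therefore have
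\[
\sum_{g'\in[g]\cap\sph(n)}\omega_r(g')=\sum_{x\in Y}\alpha(x),\qquad\text{where }\ \alpha(x)=\sum_{|t|\le r}\frac1{\nu_r(p^x(t))}.
\]
On the other hand, consider the pairs $(x,j)$ with $|g^x|=n$ and $d(x,q(j))\le\rho$, modulo the action $(x,j)\mapsto(gx,j+n)$. Summing $1/\nu_\rho(q(j))$ over them in two ways gives
\[
n=\sum_{x\in Y}\beta_\rho(x),\qquad\text{where }\ \beta_\rho(x)=\sum_{j:\ d(x,q(j))\le\rho}\frac1{\nu_\rho(q(j))}.
\]
We use this with $\rho=r\pm R$. For $\rho\le2r$ we have $\nu_\rho\ge2\rho+1$ at every vertex of $q$ or $p^x$. Together with \eqref{eq:embed}, this gives $\alpha(x)\le1$ and $\beta_\rho(x)\le1$.

We claim that
\begin{equation}\label{eq:sandwich}
\beta_{r+R}(x)-\mathrm{err}(x)\le\alpha(x)\le\beta_{r-R}(x)+\mathrm{err}(x).
\end{equation}
Here $\mathrm{err}(x)=1$ if $0$ is not $m$-fast for $g^x$, and then the claim is trivial. Otherwise
\[
\mathrm{err}(x)=\frac{4R+\#\{t:\ |t|\le r,\ t\text{ is not $m$-fast for }g^x\}}{2r+1}.
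\]
In this case Lemma~\ref{lem:sync}(b) gives $a$ with $d(p^x(t),q(a+t))\le R$ for all $m$-fast $t$, and in particular $d(x,q(a))\le R$. For such $t$,
\[
\nu_{r-R}(q(a+t))\le\nu_r(p^x(t))\le\nu_{r+R}(q(a+t)).
\]
By \eqref{eq:embed}, every index $j=a+t$ occurring in $\beta_{r+R}(x)$ has $|t|\le r+2R$. Every $j=a+t$ with $|t|\le r-2R$ occurs in $\beta_{r-R}(x)$. Comparing the sums term by term proves \eqref{eq:sandwich}.

Thus the total weight of $[g]\cap\sph(n)$ differs from $n$ by at most $\sum_{x\in Y}\mathrm{err}(x)$. Now sum over the classes. Each element of $\sph(n)$ occurs as $g^x$ at most $|K|$ times, so Corollary~\ref{cor:fast}(a) gives \eqref{eq:weights}.
\end{proof}

\subsection{The three counting functions}

\begin{proof}[Proof of Theorem \ref{thm:conj}]
If $\sigma(n)=(c(n)+o(1))\lambda^n/n$ with $c$ periodic on $\Z$, then
\[
\sum_{j\le n}\sigma(j)=\Big(\sum_{k\ge0}c(n-k)\lambda^{-k}+o(1)\Big)\frac{\lambda^n}n ,
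\]
and the new coefficient is again periodic. In each of the three cases it is positive by Proposition~\ref{prop:bounds}.

For $\phi_{cj}$, apply Lemma~\ref{lem:typical} and Proposition~\ref{prop:limit} with $\Theta=\mathrm{Aut}(K)$. For $\phi_{pc}$, take $\Theta=\{\alpha:K\rtimes_\alpha\Z\cong K\times\Z\}$, which selects exactly the primitive classes among the typical ones.

It remains to treat $\phi_{cm}$. Elements with the same image in $G/K$ have a common power, so passing to $G/K$ changes neither $\phi_{cm}$ nor $\lambda$. The group $G/K$ is acylindrically hyperbolic \cite[Lemma 3.9]{MO}, so we may assume $K=1$. A typical class $[g]$ then has $E^+(g)=\langle g\rangle$, and the typical classes commensurable with it are $[g]$ and $[g^{-1}]$. We show that only $o(\lambda^n)$ minimal elements $g\in\sph(n)$ of typical classes are conjugate to their inverses. By Lemmas~\ref{lem:regular}(c) and~\ref{lem:typical}, this gives $\phi_{cm}(n)\sim\frac12\phi_{cj}(n)$ and finishes the proof.

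Let $k=\lfloor n/8\rfloor$. At the cost of discarding $C\theta^m\lambda^n$ elements, assume that $0,k,2k,3k$ are $m$-fast for $g$. If $ug^{-1}u^{-1}=g$, then $t\mapsto up_g(-t)$ is a $g$-path of period $n$. By Lemma~\ref{lem:sync}(b), there is $b\in\Z$ with
\[
d(p_g(t),up_g(b-t))\le R\qquad(t=0,k,2k,3k).
\]
The intervals $[0,2k]$ and $[4k,6k]$ are disjoint modulo $n$. So one of the intervals $I=[0,k]$, $I=[2k,3k]$ is disjoint from $b-I$ modulo $n$. The element that $p_g$ reads along $I$ is the inverse of the element read along $b-I$, up to multiplication on both sides by elements of $\ball(R)$. Hence $g$ is determined by these two multipliers, the choice of $I$, the residue of $b$ modulo $n$, and the parts of $W_g$ outside $I$. This leaves at most $Cn|\ball(R)|^2\lambda^{n-k}=o(\lambda^n)$ possibilities. Letting $m\to\infty$ proves the claim.
\end{proof}

\end{document}
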